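\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\newsection}[1]
{\subsection{#1}\setcounter{theorem}{0}\setcounter{equation}{0}\par\noindent}
\renewcommand{\thesubsection}{\arabic{subsection}}
\renewcommand{\theequation}{\thesubsection.\arabic{equation}}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\thesubsection.\arabic{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\ext}{{\R^3\backslash\K}}
\newcommand{\e}{\varepsilon}
\newcommand{\cd}{\,\cdot\,}
\newcommand{\ls}{\lesssim}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Almost global existence outside of obstacles]
{A necessary and sufficient condition for almost global existence
outside of obstacles in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

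\maketitle

\newsection{Introduction}

In this paper we determine the obstacles outside of which all quadratic
quasilinear systems of wave equations in three space dimensions have almost
global solutions for small data. They are exactly the obstacles whose cutoff
resolvent grows at most polynomially on the real axis. Outside of any other
obstacle, one fixed semilinear system has solutions of arbitrarily small size
$\e$ that blow up by time $\e^{-2-\delta}$. When almost global existence
holds, we prove it with the constant of John and H\"ormander. We also find, up
to the power of a logarithm, the best lifespan that is valid with no
geometric assumption.

Almost global existence in Minkowski space is due to John and Klainerman
\cite{JK}. Keel, Smith and Sogge \cite{KSS} proved it for multiple speed
systems outside of star-shaped obstacles. Proofs without the scaling vector
field were given by Metcalfe and Sogge \cite{MS2} and by Kubo \cite{Ku}, who
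allowed nontrapping obstacles. Trapped rays were first admitted by Metcalfe
and Sogge \cite{MS1}, who proved global existence under a null condition,
assuming exponential decay of local energy with a loss of derivatives.
Helms and Metcalfe \cite{HM} used the same assumption for nonlinearities
depending on $u$, and observed that sufficiently fast polynomial decay would
do. These are all sufficient conditions. We do not know of an earlier example
of an obstacle with connected exterior for which the theorem of \cite{KSS}
fails.

Our existence proof uses the geometry in only one pointwise estimate, which
loses a fixed number of derivatives. The loss is then recovered by
interpolation. In the other direction, superpolynomial growth of the
resolvent produces quasimodes, but it says nothing about where they live or
about the nearby spectrum. So we do not look for an unstable mode directly.
We let the data depend on a complex parameter, and use a Bernstein-type
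inequality to show that exponential growth occurs for some value of it.

Let us set up the problem. An {\it obstacle} $\K$ is the closure of a nonempty
bounded open subset of $\R^3$ with smooth boundary, such that $\ext$ is
connected. As in \cite{KSS}, the systems are
\begin{equation}\label{eq}
\begin{cases}
\square_{c_I}u^I=Q^I(du,d^2u),\quad (t,x)\in\R_+\times\ext,\\
u|_{\partial\K}=0,\\
u(0,\cd)=f,\quad \partial_tu(0,\cd)=g.
\end{cases}
\end{equation}
Here $I$ runs over a finite set, $c_I>0$,
$\square_{c}=\partial_t^2-c^2\Delta$, $\square=\square_1$, and
$$
Q^I=B^I(du)+\sum B^{IJ,jk}_{K,l}\,\partial_lu^K\partial_j\partial_ku^J,
\qquad B^{IJ,jk}_{K,l}=B^{JI,jk}_{K,l}=B^{IJ,kj}_{K,l}.
$$
The $B^I$ are quadratic forms, all coefficients are real constants, and
$\partial_0=\partial_t$. We measure the data in the norm of \cite{KSS},
$$
\|(f,g)\|_N=\sum_{|\alpha|\le N}\|\langle x\rangle^{|\alpha|}\partial_x^\alpha f\|_{2}
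+\sum_{|\alpha|\le N-1}\|\langle x\rangle^{|\alpha|+1}\partial_x^\alpha g\|_{2}.
$$
Smooth will always mean smooth up to the boundary. Smooth data are
{\it compatible} if all the derivatives $\partial_t^ju(0,\cd)$, computed from
the equation, vanish on $\partial\K$. Let $T_N(\e)$ be the supremum of the $T$
such that \eqref{eq} has a smooth solution on $[0,T]$ for all compatible data
with $\|(f,g)\|_N\le\e$.

Let $H=-\Delta$ on $\ext$ with Dirichlet conditions, and let
$R(\lambda)=(H-\lambda^2)^{-1}$, continued from $\im\lambda>0$. We call $\K$
{\it tame} if for each $\chi\in C_0^\infty(\R^3)$ there are $C,p$ with
\begin{equation}\label{tame}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le C(1+|\lambda|)^p,\qquad\lambda\in\R.
\end{equation}
Finally, let $Q_0(v,w)=\partial_tv\,\partial_tw-\nabla_xv\cdot\nabla_xw$, and
consider the system
\begin{equation}\label{S1}
\square v_1=\square v_2=0,\qquad \square w=2Q_0(v_1,v_2),\qquad
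\square z=Q_0(z,z)+Q_0(w,z)
\end{equation}
for four complex-valued functions. Their real and imaginary parts satisfy a
single speed semilinear system of the form \eqref{eq}. Our main result is the
following.

\begin{theorem}\label{main}
Let $\K$ be an obstacle.

{\rm(a)} If $\K$ is tame, then for every system \eqref{eq} there are $N$ and
$\kappa,\e_0>0$ such that
$$T_N(\e)\ge\exp(\kappa/\e),\qquad 0<\e\le\e_0.$$

{\rm(b)} If $\K$ is not tame, then for the system \eqref{S1}, every $N$ and
every $\delta>0$, there is a sequence $\e\to0$ along which
$$T_N(\e)\le\e^{-2-\delta}.$$
\end{theorem}

Thus Theorem 1.1 of \cite{KSS} holds outside of $\K$ if and only if $\K$ is
tame. The exponent $2$ is optimal for \eqref{S1}; see the end of \S8. Since
\eqref{S1} satisfies the null condition, tameness is also necessary for global
existence theorems such as that of \cite{MS1}.

Nontrapping obstacles are tame, as are Ikawa's unions of strictly convex
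bodies. By Chandler-Wilde, Spence, Gibbs and Smyshlyaev \cite{CSGS}, so is
every obstacle whose outward normal satisfies $x_3n_3\ge0$. This allows
continuous families of trapped rays, for example between the parallel faces
of two rounded cubes. Elliptic periodic rays give examples that are not tame
\cite{CP}.

We next make the constant explicit. Fix $f,g\in C_0^\infty(\ext)$, and let
$T_\e$ be the lifespan of the smooth solution with data $(\e f,\e g)$. Let
$u_L$ be the linear Dirichlet wave with data $(f,g)$, and define its radiation
field by
$$
V_0^I(q,\omega)=\lim_{t\to\infty}(r\partial_ru_L^I)\bigl(t,(c_It+q)\omega\bigr),
\qquad (q,\omega)\in\R\times S^2.
$$
The existence of the limit is shown in \S5. For each speed $c$, put
$\xi=(-c,\omega)$ and consider the asymptotic system
\begin{equation}\label{asym}
-2c^2\partial_\sigma V^I=Q^I(\xi\otimes V,\ \xi\otimes\xi\otimes\partial_qV),
\quad V^I|_{\sigma=0}=V^I_0,\qquad c_I=c,
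\end{equation}
in which $V^J=0$ if $c_J\ne c$. Let $\tau_*\in(0,\infty]$ be the supremum of
the $\tau$ such that each of these systems has a solution on
$0\le\sigma\le\tau$ that is bounded with all its derivatives.

\begin{theorem}\label{constant}
If $\K$ is tame, then $\liminf_{\e\to0}\e\ln T_\e\ge\tau_*$.
\end{theorem}

For the scalar equation $\square u=\sum g^{jkl}\partial_lu\,\partial_j\partial_ku$,
\eqref{asym} is Burgers' equation and
$1/\tau_*=\sup\bigl(-\frac12\sum g^{jkl}\xi_j\xi_k\xi_l\,\partial_qV_0\bigr)$.
This is the constant found in Minkowski space by John \cite{J87} and
H\"ormander \cite{H}. Outside of obstacles, bounds of this type were obtained
by Godin \cite{G} for radial solutions, and by Katayama and Kubo \cite{KK} for
scalar semilinear equations and nontrapping obstacles. Equality holds for a
class of examples in \cite{KK}, so the constant cannot be increased in
general. We do not prove a matching upper bound for general data. For two
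space dimensions, see Ding, Hou and Yin \cite{DHY}.

For an arbitrary obstacle, the energy method gives $T_N(\e)\ge c/\e$. Our last
result says that this can be improved by powers of $\ln(1/\e)$ and by no more.
Call $\K$ a {\it resonator} if it is disjoint from the open unit ball and
$S^2\backslash\K$ lies in a spherical cap of angular radius less than $\pi/6$.
An example is a spherical shell with a small hole and rounded edges. We use the
complex system
\begin{equation}\label{S2}
\square_2v=0,\qquad \square z=Q_0(z,z)+\partial_tv\,\partial_tz.
\end{equation}

\begin{theorem}\label{general}
{\rm(a)} For every obstacle, every system \eqref{eq} and every $j\ge1$, there
is an $N$ such that $T_N(\e)\ge\e^{-1}(\ln(1/\e))^j$ for all small $\e$.

{\rm(b)} For a resonator, the system \eqref{S2} and every $N\ge4$, we have
$T_N(\e)\le\e^{-1}(\ln(1/\e))^{25N+4}$ for all small $\e$.
\end{theorem}

The upper bounds concern the particular systems \eqref{S1} and \eqref{S2}. They
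do not decide what happens for a given scalar equation, such as
$\square u=(\partial_tu)^2$, when $\K$ is not tame.

The linear estimates occupy \S2 and \S3. In \S4 we combine them with energy
estimates to prove Theorem \ref{main}(a). Theorems \ref{constant} and
\ref{general}(a) are proved in \S5 and \S6. We construct quasimodes in \S7 and
use them in \S8 to prove the two blow-up results. These last two sections do
not depend on the existence proofs.

\newsection{Local decay estimates outside of obstacles}

In \S2--\S6 we rescale so that $\K\subset\{r<1\}$, where $r=|x|$. We fix a
smooth radial function $\beta$ with $\beta=0$ for $r\le1$ and $\beta=1$ for
$r\ge2$. Let $Z$ denote the fields $\partial_t$, $\partial_j$ and
$\Omega_{ij}=x_i\partial_j-x_j\partial_i$, and write
$$v'=(\partial_tv,\nabla_xv),\qquad |v|_l=\sum_{|\alpha|\le l}|Z^\alpha v|.$$
On bounded sets $|v|_l$ is comparable to $\sum_{|\alpha|\le l}|\partial^\alpha v|$.
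For $r\ge1$ it is uniformly comparable to the sum formed with
$\partial_t,\partial_r,\Omega_{ij}$. Implicit constants never depend on $T$.

We quote two facts that hold for every obstacle. First, $\chi R(\lambda)\chi$
is holomorphic near the whole real axis, including $\lambda=0$
\cite[Chapter 4]{DZ}. Second, by Burq \cite[Theorem 2]{B},
\begin{equation}\label{burq}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le Ce^{C|\lambda|},\qquad\lambda\in\R.
\end{equation}
To treat two situations at once, let
\begin{equation}\label{theta}
\Theta(t)=(1+t)^{-2}\ \text{ if $\K$ is tame},\qquad\text{or}\qquad
\Theta(t)=(\ln(2+t))^{-\nu}\ \text{ for any $\K$},
\end{equation}
where $\nu>0$ is fixed.

\begin{proposition}\label{local}
There is an integer $D_0$, depending only on $\K$ and $\Theta$, with the
following property. Let $v$ be smooth for $0\le t\le T$ and vanish on
$\partial\K$. Suppose that its Cauchy data and $G=\square v$ are supported in
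$r\le2$. Then for each $l$, with $g(t)=\sup_x|G(t,x)|_{l+D_0}$,
\begin{equation}\label{loc}
\sup_{r\le2}|v(t,x)|_l\ls\Theta(t)\sup_{s\le1,\,x}|v(s,x)|_{l+D_0}
+g(t)+\int_0^t\Theta(t-s)g(s)\,ds.
\end{equation}
\end{proposition}

It is important that $D_0$ does not depend on $l$. The proof rests on the next
lemma, in which $\chi\in C_0^\infty$ equals one for $r\le4$.

\begin{lemma}\label{stone}
If $n$ is large enough, then
$$\Bigl\|\chi\frac{\sin t\sqrt H}{\sqrt H}(1+H)^{-n}\chi\Bigr\|_{L^2\to L^2}
\ls\Theta(t),\qquad t\ge0.$$
\end{lemma}

\begin{proof}
Let $R_0$ be the free resolvent, $S=\chi R\chi$ and $S_0=\chi R_0\chi$. For
$\im\lambda>0$,
$$\beta R=R_0(\beta-[\Delta,\beta]R),\qquad R\beta=(\beta+R[\Delta,\beta])R_0.$$
Inserting $1=(1-\beta^2)+\beta^2$ between the factors of
$\partial_\lambda R=2\lambda R^2$ gives a form of Vodev's identity \cite{V}:
\begin{equation}\label{vodev}
\partial_\lambda S=2\lambda S(1-\beta^2)S
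+(\beta+S[\Delta,\beta])\,\partial_\lambda S_0\,(\beta-[\Delta,\beta]S).
\end{equation}
This continues to real $\lambda$. The explicit kernel of $R_0$ shows that each
$\partial_\lambda^jS_0$ is $O(1+|\lambda|)$ from $L^2$ to $H^1$. By elliptic
regularity, \eqref{tame} and \eqref{burq} also hold from $L^2$ to $H^1$, with
other constants. Differentiating \eqref{vodev}, we see by induction that every
$\partial_\lambda^jS:L^2\to H^1$ is polynomially bounded if $\K$ is tame, and
exponentially bounded in general.

For an even, sufficiently decaying function $h$, Stone's formula reads
$$
\chi\frac{\sin t\sqrt H}{\sqrt H}h(\sqrt H)\chi
=\frac1{\pi i}\int_\R\sin(t\lambda)\,h(\lambda)S(\lambda)\,d\lambda.
$$
We may assume that $t$ is large. In the tame case, take $h=(1+\lambda^2)^{-n}$
and integrate by parts twice. In general, split this $h$ smoothly at
$|\lambda|\approx s=c\ln t$. One integration by parts bounds the low frequency
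part by $Ct^{-1}e^{Cs}$, which is $O(t^{-1/2})$ for small $c$. The spectral
theorem bounds the remainder by $Cs^{-2n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $D_0=2n+4$. The case $t\le1$ is trivial. Multiply $v$ by a function of $t$
that vanishes near $0$ and equals one for $t\ge1$. This adds to the forcing
term a commutator supported in $t\le1$, $r\le3$, which accounts for the first
term in \eqref{loc}. So we may assume that $v$ vanishes near $t=0$ and that $G$
is supported in $r\le3$.

Iterating $(1+H)v=(1-\partial_t^2)v+G$ gives
$$v=(1+H)^{-n}(1-\partial_t^2)^nv+\sum_{i<n}(1+H)^{-i-1}(1-\partial_t^2)^iG.$$
We apply Duhamel's formula and Lemma \ref{stone} to the first term. The same
can be done for $\partial_t^jv$, and so
$$
\|\chi\partial_t^jv(t)\|_2\ls\sum_{i\le j+2n}\Bigl(\|\partial_t^iG(t)\|_2
+\int_0^t\Theta(t-s)\|\partial_s^iG(s)\|_2\,ds\Bigr).
$$
By Sobolev embedding and local elliptic regularity for
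$\Delta v=\partial_t^2v-G$, the left side of \eqref{loc} is controlled by
$\sum_{j\le l+3}\|\chi\partial_t^jv(t)\|_2+\sum_{|\alpha|\le l+1}\|\partial^\alpha G(t)\|_2$.
This proves \eqref{loc}.
\end{proof}

\newsection{Pointwise estimates outside of tame obstacles}

The estimate in this section is related to the weighted $L^\infty$ estimates of
\cite{Ku} and \cite{KK}. We prove it by integrating along radial
characteristics, in the manner of John \cite{J83}. Given positive numbers
$c_J$, set $q=r-t$ and
\begin{gather*}
\Lambda=\min_J(1+|r-c_Jt|),\qquad \Phi=(1+t+r)^{-1/2}(1+|q|)^{-1/2},\\
W=1+t+(1+r)(1+|q|)^{3/4}.
\end{gather*}
For $r\ge1$, let $\omega=x/r$, $\xi=(-1,\omega)$,
$\partial_\pm=\partial_t\pm\partial_r$ and $P=-\frac12\partial_-(ru)$.

\begin{theorem}\label{point}
Let $\K$ be tame and let $D\ge D_0+4$, where $D_0$ corresponds to
$\Theta=(1+t)^{-2}$. Fix $k$ and put $m=k+D$. Let $u$ be smooth for
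$0\le t\le T$, vanish on $\partial\K$, and satisfy
\begin{gather}
\sup_{t=0}\bigl((1+r)|u|_m+(1+r)^2|u'|_m\bigr)+\sup_{t\le1,\,r\le3}|u|_m\le M_0,
\label{M0}\\
|\square u|_m\le M_1(1+r)^{-2}\Lambda^{-5/4}.\label{M1}
\end{gather}
Then, with $M=M_0+M_1$,
\begin{align}
|u|_{k+2}&\ls M\Phi,\label{p1}\\
W|u'|_k&\ls M+M_1\ln(2+t)\,(1+|q|)^{-1/4},\label{p2}\\
|ru'-\xi P|_k&\ls M(1+t+r)^{-1/2}(1+|q|)^{-1/4},\qquad r\ge1.\label{p3}
\end{align}
\end{theorem}

By rescaling $t$, the same holds for $\square_c$, with $q=r-ct$,
$\xi=(-c,\omega)$, $P=-\frac1{2c}(\partial_t-c\partial_r)(ru)$, and $t\le1/c$ in
\eqref{M0}. We begin with an estimate in Minkowski space.

\begin{lemma}\label{free}
Let $v\in C^\infty([0,T]\times\R^3)$ satisfy $(1+r)|v|+(1+r)^2|v'|\le1$ at
$t=0$. Suppose that $|\square v|\le g(t,r)$, where $g\ge0$ and
\begin{equation}\label{ray}
\int_0^a\rho\,g(a-\rho,\rho)\,d\rho\ls(1+a)^{-1},\qquad a\ge0.
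\end{equation}
Then $|v|\ls\Phi$. Condition \eqref{ray} holds for $g=(1+r)^{-2}\Lambda^{-5/4}$
and for $g=(1+t)^{-1}{\bf 1}_{r\le2}$.
\end{lemma}

\begin{proof}
Since $\ln(y/x)\le(y-x)/\sqrt{xy}$ for $0<x\le y$,
\begin{equation}\label{mean}
\frac1{2r}\int_{|t-r|}^{t+r}\frac{da}{1+a}\le\Phi.
\end{equation}
The mean of a radial function $h$ over the sphere of radius $t$ about $x$ is
$(2rt)^{-1}\int_{|t-r|}^{t+r}ah(a)\,da$. So Kirchhoff's formula and
\eqref{mean} bound the contribution of the data by $C\Phi+C(1+t+r)^{-1}\ls\Phi$.
If the data vanish, positivity of the fundamental solution gives
\begin{equation}\label{radial}
r|v(t,x)|\le\frac12\int_0^t\int_{|r-(t-s)|}^{r+t-s}\rho\,g(s,\rho)\,d\rho\,ds.
\end{equation}
Here $a=s+\rho$ lies in $[|t-r|,t+r]$, so \eqref{ray} and \eqref{mean} give the
bound.

The second example clearly satisfies \eqref{ray}. For the first, consider one
speed $c$ at a time. The function $\rho-c(a-\rho)$ vanishes at
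$\rho_0=ca/(1+c)$. The range $\rho\le\rho_0/2$ contributes
$O((1+a)^{-5/4}\ln(2+a))$, and the rest contributes $O((1+a)^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{point}]
Let $F=\square u$. Let $u_0$ solve $\square u_0=\beta F$ on $\R^3$, with the
Cauchy data of $\beta u$, and write
\begin{equation}\label{split}
u=\beta u_0+u_1,\qquad G=\square u_1=(1-\beta^2)F+[\Delta,\beta]u_0.
\end{equation}
The function $u_0-\beta u$ has zero Cauchy data and forcing term
$[\Delta,\beta]u$. Hence its derivatives of order at most $m+1$ at $t=0$ are
$O(M_0)$ and supported in $r\le2$. Lemma \ref{free} therefore applies to
$Z^\alpha u_0$ and gives $|u_0|_m\ls M\Phi$.

It follows that $|G|_{m-1}\ls M/(1+t)$. Both $G$ and the data of $u_1$ are
supported in $r\le2$, so Proposition \ref{local} gives
$|u_1|_{k+3}\ls M/(1+t)$ for $r\le2$. Next, $\beta u_1$ solves a boundaryless
equation with forcing term $\beta G-[\Delta,\beta]u_1$. Another application of
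Lemma \ref{free} gives $|\beta u_1|_{k+2}\ls M\Phi$. This proves \eqref{p1}.

Now let $r\ge1$, and let $\psi=\Gamma(ru)$, where $\Gamma$ is a product of at
most $k$ of the fields $\partial_t,\partial_r,\Omega_{ij}$. Since
\begin{equation}\label{char}
\partial_+\partial_-(ru)=rF+r^{-1}\Delta_\omega u,
\end{equation}
we have
$$|\partial_+\partial_-\psi|\ls M_1r^{-1}\Lambda^{-5/4}+Mr^{-1}\Phi.$$

We first integrate along the incoming ray $s+\rho=a=t+r$, starting from $s=0$.
By \eqref{M0} and \eqref{ray}, the data and the first term contribute
$O(M/(1+a))$. The second term contributes at most
$$
CM(1+a)^{-1/2}\int_1^a\rho^{-1}(1+|a-2\rho|)^{-1/2}\,d\rho\ls M\frac{\ln(2+a)}{1+a}.
$$
Thus $|\partial_+(ru)|_k\ls M(1+t+r)^{-3/4}$. The difference $ru'-\xi P$ is a
combination of $\partial_+(ru)$, $u$ and $\Omega_{ij}u$, with coefficients that
are smooth functions of $\omega$. So \eqref{p3} follows.

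We next integrate along the outgoing ray $\rho-s=q$, starting where it meets
$\rho=1$ or $s=0$. There $|\partial_-\psi|\ls M/(1+|q|)$, by \eqref{p1} or
\eqref{M0}. On the ray, $\rho^{-1}\Phi\le\rho^{-5/4}(1+|q|)^{-3/4}$. We also
have, for each speed $c$,
$$
\int\rho^{-1}\bigl(1+|cq+(1-c)\rho|\bigr)^{-5/4}\,d\rho\ls\frac{\ln(2+t)}{1+|q|},
$$
where the integral is over an interval in $[1,\infty)$ of length at most $t$.
This is clear on the set where $|cq+(1-c)\rho|\ge c|q|/2$. The complementary set
is empty if $c=1$. If $c\ne1$, then $\rho\gtrsim1+|q|$ on it, and the second
factor is integrable. We conclude that
$$|P|_k\ls M(1+|q|)^{-3/4}+M_1\ln(2+t)(1+|q|)^{-1}.$$
Together with \eqref{p3}, this bounds $(1+r)(1+|q|)^{3/4}|u'|_k$ by the right
side of \eqref{p2} for $r\ge1$. It also bounds $(1+t)|u'|_k$ if, in addition,
$r\ge t/2$. In the remaining cases of \eqref{p2} we have $\Phi\ls(1+t)^{-1}$,
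and we use \eqref{p1}.
\end{proof}

\newsection{$L^2$ estimates and almost global existence outside of tame obstacles}

We use the standard local theory; see \cite[\S9]{KSS1}, and \cite[\S10]{KSS} for
nondiagonal systems. It provides $s_0$ and $\delta_0>0$ with the following
properties. Small, compatible, compactly supported data have a unique smooth
solution for a short time, with finite speed of propagation. A solution on
$[0,T)$ extends beyond $T$ if $|u'|\le\delta_0$ and
$\sum_{|\alpha|\le s_0}\|\partial^\alpha u'(t)\|_2$ remains bounded.

It suffices to prove the lower bounds on $T_N(\e)$ for compactly supported data.
Indeed, multiplying the data by $1-\beta(x/R)$ preserves compatibility and
increases $\|(f,g)\|_N$ by at most a factor independent of $R\ge1$. By finite
speed of propagation, the corresponding solutions agree on any compact set once
$R$ is large.

Fix $k\ge\max(5,s_0)$ and $N=2k+3$, and suppose that $\|(f,g)\|_N\le\e$. When
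$u'$ is small, we can solve \eqref{eq} for $\partial_t^2u$. By induction,
$|u'|_l$ is then comparable to the corresponding sum without $\partial_t$,
wherever the latter is small. The same is true of
$\sum_{|\alpha|\le l}|\partial^\alpha u'|$. This allows us to use the
interpolation inequality
\begin{equation}\label{interp}
\|h\|_{C^l}\ls\|h\|_{C^a}^{1-\theta}\|h\|_{C^b}^{\theta},\qquad l=(1-\theta)a+\theta b,
\end{equation}
at a fixed time. Together with Sobolev embedding on dyadic annuli, it also
shows that
\begin{equation}\label{data}
(1+r)|u|_{2k}+(1+r)^2|u'|_{2k}\ls\e\qquad\text{at }t=0.
\end{equation}
Put
$$\mu(t)=\sum_{|\alpha|\le k}\|\partial^\alpha u'(t)\|_\infty,\qquad
E(t)=\sum_{|\alpha|\le2k}\|\partial^\alpha u'(t)\|_2.$$

\begin{lemma}\label{energy}
Let $\K$ be any obstacle. If $\mu\le\delta_0$ on $[0,T]$, with $\delta_0$ small
enough, then $E(t)\le C\e\exp\bigl(C\int_0^t\mu\bigr)$.
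\end{lemma}

\begin{proof}
Write \eqref{eq} as $\square_\gamma u=B(du)$, moving the quasilinear terms to the
left. The coefficients $\gamma$ are linear in $u'$. By the symmetry conditions
there is an energy density $e(v)\approx|v'|^2$ such that, if $v$ vanishes on
$\partial\K$,
\begin{equation}\label{en}
\frac d{dt}\int e(v)\,dx\le2\int\langle\partial_tv,\square_\gamma v\rangle\,dx
+C\mu\int e(v)\,dx;
\end{equation}
see \cite[\S5]{KSS}. We apply this to $v=\partial_t^ju$ with $j\le2k$. Each term of
$\square_\gamma v$ is a product $\partial^au'\,\partial^bu'$ with $|a|\le k$ and
$|b|\le2k$, so $\|\square_\gamma v\|_2\ls\mu E$. The Dirichlet elliptic estimate
$\|\nabla h\|_{H^{l+1}}\ls\|\Delta h\|_{H^l}+\|\nabla h\|_2$ and induction on the
number of spatial derivatives give
$$
E\ls\sum_{j\le2k}\|\partial_t^ju'\|_2+\sum_{|\alpha|\le2k-1}\|\partial^\alpha Q\|_2
\ls\sum_{j\le2k}\|\partial_t^ju'\|_2+\mu E.
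$$
We absorb the last term and use Gronwall's inequality.
\end{proof}

Now let $\K$ be tame. Take $D=\max(D_0+4,s_0)$ and
$$k=18D+26,\qquad n=k+6D+8,\qquad m=k+D.$$
These are chosen so that
\begin{equation}\label{indices}
n=\tfrac23k+\tfrac13(2k-2),\qquad m+1=\tfrac56k+\tfrac16(n-2).
\end{equation}
Let $W_I$ be the weight $W$ with $q=r-c_It$. Below, $C_0$ denotes constants that
are independent of the parameters $A$ and $\tau$, while $C_1$ may depend on them.

\begin{proposition}\label{boot}
Fix $A,\tau>0$, and let $\e$ be small in terms of them. Suppose that
$T\le\exp(\tau/\e)$ and that, for all $I$,
\begin{equation}\label{H}
W_I\,|(u^I)'|_k\le A\e,\qquad 0\le t\le T.
\end{equation}
Then
\begin{equation}\label{high}
E+(1+r)|u'|_{n-2}\le C_1\e,
\end{equation}
and each $u^I$ satisfies \eqref{M0} and \eqref{M1}, for the speed $c_I$, with
$M_0=C_0\e$ and $M_1=C_1\e^2$. Consequently,
\begin{equation}\label{improved}
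W_I\,|(u^I)'|_k\le C_0\e+C_1\e^2\ln(2+t)\,(1+|r-c_It|)^{-1/4}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{H}, $|u'|_k\ls A\e/(1+t)$. So Lemma \ref{energy} gives $E\le C_1\e$,
and $E\le C_0\e$ for $t\le\max_Ic_I^{-1}$. On bounded sets the boundary condition
lets us control $u$ by $\sup|\nabla u|$. Thus \eqref{M0} follows from
\eqref{data} and Sobolev embedding.

On $r\le2$ we interpolate between \eqref{H} and the bound
$\|u'\|_{C^{2k-2}}\ls E$. By \eqref{interp} and \eqref{indices},
$$
L(t):=\sup_{r\le2}\bigl(|u|+|u'|_n\bigr)\le C_1\e(1+t)^{-2/3}.
$$
In particular $\int_0^TL^2\,dt\le C_1\e^2$.

Let $Y=\sum_{|\alpha|\le n}\int e(\beta Z^\alpha u)\,dx$, so that
$\||u'|_n\|_2^2\ls Y+L^2$ and $Y(0)\ls\e^2$. Since $n\le2k$, we have
$|\square_\gamma Z^\alpha u|\ls|u'|_k|u'|_n$. The commutator
$[\square_\gamma,\beta]Z^\alpha u$ is $O(L)$ and is supported in $r\le2$, where
$\partial_t(\beta Z^\alpha u)$ is also $O(L)$. Therefore \eqref{en} gives
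$$\frac{dY}{dt}\ls\frac{A\e}{1+t}(Y+L^2)+L^2,$$
and so $Y\le C_1\e^2$. The weighted Sobolev inequality
$(1+r)|h|\ls\||h|_2\|_2$ (see \cite[\S3]{KSS}) now yields \eqref{high}.

By \eqref{H} we also have $(1+r)|u'|_k\le C_1\e\Lambda^{-3/4}$. We interpolate
between this and \eqref{high}, on $r\le2$ and on each shell $r_0\le r\le r_0+1$,
$r_0\ge1$, viewed as $[0,1]\times S^2$. The weights vary by a bounded factor on
these sets, so \eqref{indices} gives
$$|u'|_{m+1}\le C_1\e(1+r)^{-1}\Lambda^{-5/8}.$$
Since $|Q|_m\ls|u'|_{m+1}^2$, we obtain \eqref{M1}. Finally, \eqref{improved}
follows from \eqref{p2}, because $M_1\le\e$ for small $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Fix $C_0$ in \eqref{improved} so large that the left side is at most $C_0\e$ at
$t=0$. Take $A=4C_0$ and $\tau=1$, and choose $0<\kappa\le1$ with
$2C_1\kappa\le C_0$. As long as \eqref{H} holds and $T\le\exp(\kappa/\e)$,
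\eqref{improved} shows that \eqref{H} holds with $A/2$ in place of $A$. The
supremum of its left side is continuous in time, since $u$ has compact support in
$x$. Hence \eqref{H} and \eqref{high} persist, and the solution can be continued
up to time $\exp(\kappa/\e)$.
\end{proof}

\newsection{The John--H\"ormander lower bound outside of tame obstacles}

We prove Theorem \ref{constant} by a compactness argument. For the speed $c$,
\eqref{char} reads
\begin{equation}\label{transport}
-2c(\partial_t+c\partial_r)P=r\,\square_cu+c^2r^{-1}\Delta_\omega u.
\end{equation}
Theorem \ref{point} applies to $u_L$ for every $k$, with $M_1=0$. For $u_L$, the
right side of \eqref{transport} and its derivatives are therefore $O(r^{-3/2})$.
So the corresponding function $P_L$ converges along outgoing rays, with all its
derivatives. By \eqref{p3} the limit is $V_0$, and by \eqref{p1} and \eqref{p2}
all derivatives of $V_0$ are $O((1+|q|)^{-3/4})$.

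Fix $0<\tau<\tau_*$. On $[0,\tau]$ we may regard \eqref{asym} as a linear
homogeneous symmetric hyperbolic system whose coefficients are bounded with all
their derivatives. Energy estimates on domains of dependence show that $V$
inherits the decay of $V_0$. Thus, for all the speeds,
\begin{equation}\label{A1}
(1+|q|)^{3/4}\sum_{a+|b|\le k}|\partial_q^a\Omega^bV|\le A_1,\qquad 0\le\sigma\le\tau.
\end{equation}

Let $A\ge2C_0$ be large, and suppose that $T_\e\le\exp(\tau/\e)$ along a sequence
$\e\to0$. By Proposition \ref{boot} and the continuation principle, there is a
first time $t_\e\le\exp(\tau/\e)$ at which equality holds in \eqref{H}, at some
point $x_\e$ and for some $I$. We may take $I$ fixed, and we write $c=c_I$. By
\eqref{improved}, $q_\e=|x_\e|-ct_\e$ is bounded and $\sigma_\e=\e\ln t_\e$ is
bounded away from zero. Passing to a subsequence, we have
$\sigma_\e\to\sigma_0\in(0,\tau]$.

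Put $V_\e^J=0$ if $c_J\ne c$. If $c_J=c$, put
$$V^J_\e(\sigma,q,\omega)=\e^{-1}P^J\bigl(t,(ct+q)\omega\bigr),\qquad
t=e^{\sigma/\e},\quad 0<\sigma\le\sigma_\e,$$
and extend $V_\e$ to be constant in $\sigma$ beyond $\sigma_\e$. By \eqref{high}
and \eqref{p1}, $V_\e$ and its $(q,\omega)$ derivatives of order at most $k+1$ are
bounded by $C_1$.

Let $q$ remain bounded and let $\sigma\le\sigma_\e$ remain bounded away from zero.
Then $t$ is exponentially large in $1/\e$, and $t/r\to1/c$. The components of
speed other than $c$ satisfy $r|(u^J)'|_k=O(\e t^{-3/4})$, by \eqref{H}. Those of
speed $c$ satisfy
\begin{equation}\label{errors}
|ru'-\xi P|_k=O(\e t^{-1/2}),\qquad |(\partial_t+c\partial_r)P|_k=O(\e t^{-1}),
\end{equation}
by \eqref{p3} and \eqref{transport}. Hence
$$\e^{-1}r\,du=\xi\otimes V_\e+o(1),\qquad
\e^{-1}r\,d^2u=\xi\otimes\xi\otimes\partial_qV_\e+o(1).$$
Multiply \eqref{transport} by $ct/\e^2$, and note that
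$\partial_\sigma=\e^{-1}t(\partial_t+c\partial_r)$. By \eqref{p1}, the angular term
becomes $O(\e^{-1}t^{-1/2})$. So $V_\e$ satisfies the equation in \eqref{asym} up
to an error $o(1)$. By the Arzel\`a--Ascoli theorem, a subsequence converges
locally uniformly in $\sigma>0$, with $k$ derivatives in $(q,\omega)$. The limit
$V_\infty$ is a bounded Lipschitz solution of that equation for
$0<\sigma\le\sigma_0$.

To find its initial value, we apply Theorem \ref{point} to $u-\e u_L$. This
function has zero Cauchy data and forcing term $Q$. Since $f,g$ are fixed and
compactly supported, the linear energy and elliptic estimates on a bounded time
interval give \eqref{M0} with $M_0\le C_1\e^2$. We already know that
$M_1\le C_1\e^2$. Thus $|P-\e P_L|\le C_1\e^2\ln(2+t)$, and so
$|V_\infty-V_0|\le C_1\sigma$. Uniqueness for symmetric hyperbolic systems gives
$V_\infty=V$.

At $(t_\e,x_\e)$ we now use \eqref{errors} to eliminate the time derivatives,
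and then \eqref{A1}. This gives
$$
A=\e^{-1}W_I|(u^I)'|_k\le C(1+|q_\e|)^{3/4}\sum_{a+|b|\le k}
|\partial_q^a\Omega^bV_\e|+o(1)\le CA_1+o(1),
$$
where $C$ depends only on $k$ and $c$. Choosing $A>CA_1$ yields a contradiction.
Hence $T_\e>\exp(\tau/\e)$ for small $\e$, which proves Theorem \ref{constant}. \qed

\newsection{Long time existence outside of arbitrary obstacles}

Here we prove Theorem \ref{general}(a). Let $\ell=\ln(1/\e)$ and
$T\le\e^{-1}\ell^j$. Take the second function $\Theta$ in \eqref{theta}, with
$\nu=4j+3$. Choose $k\ge\max(5,s_0)$ with $2k\ge D_0+7$, and let $N=2k+3$. Suppose
that
\begin{equation}\label{H2}
\mu\le\delta_0\ \text{ on }[0,T],\qquad\int_0^T\mu\,dt\le1.
\end{equation}
By Lemma \ref{energy}, $\mu\ls E\ls\e$, which improves the first assumption.
Moreover $\|\partial^\alpha Q\|_1\ls\e^2$ for $|\alpha|\le2k-1$.

We rescale each component to unit speed and decompose it as in \eqref{split}.
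We use Lemma \ref{free} for the data of $\partial^\alpha u_0$. For its forcing term
we use the standard free estimate
$$\|(-\Delta)^{-1/2}\sin(t\sqrt{-\Delta})h\|_\infty\ls(1+t)^{-1}\|h\|_{W^{3,1}}.$$
For $|\alpha|\le2k-4$ and $t\le T$, this gives
$$|\partial^\alpha u_0|\ls\e\Phi+\e^2\ln(2+t)\ls\e\Phi+\e\ell^{j+1}(1+t)^{-1}.$$
Hence $|G|_{2k-5}\ls\e\ell^{j+1}/(1+t)$. Since
$\int_0^t\Theta(t-s)(1+s)^{-1}ds\ls\Theta(t)\ln(2+t)$, Proposition \ref{local}
yields $|u_1|_2\ls\e\ell^{j+2}\Theta(t)$ for $r\le2$.

The forcing term of $(\beta u_1)'$ obeys the same bound and is supported in
$r\le2$. So only times with $|s-(t-r)|\le2$ contribute to \eqref{radial}. For
$r\ge1$ we obtain
$$|(\beta u_1)'|\ls\e\Phi+\e\ell^{j+2}r^{-1}\Theta(|t-r|)\ls\e\ell^{j+2}\Theta(t).$$
Altogether, $\|u'(t)\|_\infty\ls\e\min(1,\ell^{j+2}\Theta(t))$. We interpolate with
$\|u'\|_{C^{2k-2}}\ls\e$. Since $k/(2k-2)\le2/3$, we get
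$\mu(t)\ls\e(\ell^{j+2}\Theta(t))^{1/3}$, and so
$$\int_0^T\mu\,dt\ls\ell^{\,j+(j+2-\nu)/3}=\ell^{-1/3}.$$
This improves the second assumption in \eqref{H2} for small $\e$. The result
follows by continuity. \qed

\newsection{Quasimodes outside of obstacles that are not tame}

By a {\it quasimode} of frequency $\lambda\ge1$ and error $\eta$ we mean a real
function $\phi\in H^2\cap H_0^1(\ext)$ with
$$\|\phi\|_2=1,\qquad\|(H-\lambda^2)\phi\|_2\le\eta.$$
The first lemma is in the spirit of Stefanov's construction of quasimodes from
resonances \cite{St}.

\begin{lemma}\label{quasi}
If $\K$ is not tame, there is a fixed ball which, for every $M$, supports
quasimodes of arbitrarily large frequency $\lambda$ and error $\lambda^{-M}$.
\end{lemma}

\begin{proof}
Let \eqref{tame} fail for $\chi$, and let $\{r<R\}$ contain $\K$ and the support
of $\chi$. The left side of \eqref{tame} is even and locally bounded in $\lambda$.
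So for arbitrarily large $\lambda$ there is an outgoing solution $v=R(\lambda)h$,
with $h$ supported in $r<R$, such that
$$\|v\|_{L^2(r<R+1)}=1,\qquad\|h\|_2\le\lambda^{-2M}.$$
For $r\ge R$, expand $rv$ in orthonormal spherical harmonics. A coefficient $\psi$
of degree $l$ solves $\psi''+(\lambda^2-br^{-2})\psi=0$, where $b=l(l+1)$. As
$r\to\infty$ it satisfies $(\psi,\psi')=a(1,i\lambda)e^{i\lambda r}+o(1)$, with
$a$ constant. Constancy of the Wronskian and Green's formula give
$\lambda\sum|a|^2=|\im\int h\bar v|\le\lambda^{-2M}$.

Let $e=|\psi'|^2+(\lambda^2-br^{-2})|\psi|^2$. Direct calculation shows that
$$
e'=2br^{-3}|\psi|^2,\qquad(r^2e)'=2r(|\psi'|^2+\lambda^2|\psi|^2),\qquad
\tfrac12(|\psi|^2)''=2|\psi'|^2-e.
$$
By the first identity, $e$ increases to $2\lambda^2|a|^2$. Fix
$R\le r_1<r_2\le R+1$. Testing the third identity against a nonnegative bump
function in $(r_1,r_2)$ gives $-e(r_2)\le C\int_{r_1}^{r_2}|\psi|^2\,dr$. Integrating
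the second identity, we then find
$$\lambda^2\int_{r_2}^{R+4}|\psi|^2\,dr\ls\lambda^2|a|^2+\int_{r_1}^{r_2}|\psi|^2\,dr,$$
uniformly in $l$. Summing over the harmonics,
$$\|v\|_{L^2(r_2<r<R+4)}\ls\lambda^{-M}+\lambda^{-1}\|v\|_{L^2(r_1<r<r_2)}.$$
We iterate this over $M$ consecutive subintervals of $[R,R+1]$, obtaining
$\|v\|_{L^2(R+1<r<R+4)}\ls\lambda^{-M}$. By interior elliptic estimates,
$\|\nabla v\|_{L^2(R+2<r<R+3)}\ls\lambda^{1-M}$. Now cut off $v$ in this last
annulus, take the larger of the real and imaginary parts, and normalize. The
error is $O(\lambda^{1-M})$, and $M$ is arbitrary.
\end{proof}

For a resonator we need quasimodes with a nontrivial cubic interaction.

\begin{lemma}\label{resonator}
Let $\K$ be a resonator. For every large even $l$ there is a quasimode supported
in the closed unit ball, with frequency $l\le\lambda\le Cl$ and error $e^{-cl}$,
such that $|\int\phi^3|\ge c/l$. Here $c,C>0$ are independent of $l$.
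\end{lemma}

\begin{proof}
Choose coordinates so that the cap is centered at $e_2$. Let $\tau_1=e_3$, and let
$\tau_2,\tau_3$ be its rotations by $\pm2\pi/3$ about $e_1$. The three planes
spanned by $e_1,\tau_j$ miss the closed cap. The vectors $\xi_j=e_1+i\tau_j$ satisfy
$\xi_j\cdot\xi_j=0$, and $\xi_j\cdot\xi_k=3/2$ for $j\ne k$. So
$Y_j=(\xi_j\cdot\omega)^l$ is a spherical harmonic of degree $l$. Since
$1-|\xi_j\cdot\omega|^2$ is the squared distance from $\omega$ to the $j$-th plane,
$|Y_j|\le1$, and $Y_j$ and its gradient are exponentially small away from that plane.

We compute the Gaussian integral of $\prod_j(\xi_j\cdot x)^l$ by Wick's formula.
There are $(l!)^3/((l/2)!)^3$ pairings in which no $\xi_j$ is paired with itself,
and the Gaussian mean of $|x|^{3l}$ is $(3l+1)!!$. Hence, by Stirling's formula,
$$
\frac1{4\pi}\int_{S^2}Y_1Y_2Y_3\,d\omega
=\frac{(l!)^3\,(3/2)^{3l/2}}{((l/2)!)^3\,(3l+1)!!}\sim\frac2{3l}.
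$$
Take real and imaginary parts of the $Y_j$, and use the identity
$$24abc=(a+b+c)^3-(a+b-c)^3-(a-b+c)^3-(b+c-a)^3.$$
This produces a real spherical harmonic $Y$, a signed sum of three such parts,
with $|\int Y^3|\gtrsim1/l$. As $|Y|\le3$, we also have $1/l\ls\int Y^2\ls1$.

Let $\lambda$ be the first positive zero of the spherical Bessel function $j_l$,
so that $l\le\lambda\le Cl$. Let $J\ge0$ be the multiple of $j_l(\lambda r)$ on
$[0,1]$ with $\int_0^1J^2r^2dr=1$. Then $\int_0^1|J'|^2r^2dr\le\lambda^2$, and
$\int_0^1J^3r^2dr\ge1$ by H\"older's inequality. Fix a smooth $0\le\chi\le1$ that
equals one near the three planes and vanishes near the closed cap. The function
$\chi JY$, extended by zero outside of the unit ball, lies in $H^2\cap H^1_0(\ext)$.
Both $(1-\chi)Y$ and the error $[\Delta,\chi](JY)$ are exponentially small. We
obtain $\phi$ by normalizing.
\end{proof}

\newsection{Blow-up outside of obstacles that are not tame}

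Both upper bounds follow from the next result.

\begin{proposition}\label{blow}
Fix $R$ and $N\ge4$. Let $\lambda$ be large, $T\ge\lambda$, $0<\e<1$, and
$a=\e\lambda^{-25N}$. Suppose that $\phi$ is a quasimode supported in $r\le R$, with
frequency $\lambda$ and error $\eta=(\lambda T)^{-20}$.

{\rm(a)} If $T_N(\e)>T$ for \eqref{S1}, then $a^2T\le C\lambda^2\ln(1/a)$.

{\rm(b)} If $T_N(\e)>T$ for \eqref{S2} and $|\int\phi^3|\ge\lambda^{-2}$, then
$aT\le C\lambda^2\ln(1/a)$.

\noindent The constant depends only on $\K$, $R$ and $N$.
\end{proposition}

We shall linearize the equation for $z$ by Nirenberg's substitution $e^{-z}$
(see \cite{Kl}). Yagdjian \cite{Y} combined this substitution with parametric
resonance to obtain blow-up for equations with time-periodic coefficients. Here the
coefficients are generated by the other components of the solution, and growth is
detected by the following form of Bernstein's inequality.

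\begin{lemma}\label{bern}
Let $F$ be holomorphic near the closed unit disc. Suppose that $|F|\le1$ on
$[-1,1]$ and $|F|\le e^L$ on the disc, where $L\ge2$. Then $|F'(0)|\le CL$.
\end{lemma}

\begin{proof}
In the upper or lower half disc, the harmonic measure of the circular arc at
$\zeta$ is $\frac2\pi|\arg\frac{1+\zeta}{1-\zeta}|$. This is $O(|\zeta|)$ for
$|\zeta|\le1/2$. Since $\ln|F|$ is subharmonic, $|F|\le C$ on $|\zeta|=1/L$. Now use
Cauchy's estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{blow}]
{\bf Step 1: A long-lived linear wave.}
We first smooth $\phi$. Fix a real, even $\rho\in C_0^\infty(-1,1)$ with integral
one. Let $h(s)=\hat\rho(s-\lambda)+\hat\rho(s+\lambda)$, and replace $\phi$ by
$h(\sqrt H)\phi/h(\lambda)$. By finite speed of propagation, the new function is
supported in $r\le R+1$. Since $|h(s)-h(\lambda)|\ls|s^2-\lambda^2|$ for $s\ge0$, the
change in $\phi$ is $O(\eta)$ in $L^2$, and the change in $\int\phi^3$ is
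$O(\lambda^4\eta)$. The new $\phi$ is real and lies in the domain of every power of
$H$. The spectral theorem and elliptic regularity give
$$\|\phi\|_{H^l}\ls\lambda^l,\qquad\|\phi\|_{C^l}\ls\lambda^{l+2},\qquad
\|(1+H)^2(H-\lambda^2)\phi\|_2\ls\lambda^4\eta.$$

Let $U$ be the smooth Dirichlet solution of $\square U=0$ with data
$(\phi,i\lambda\phi)$. For $0\le t\le2T$, Duhamel's formula shows that
$U-e^{i\lambda t}\phi$ and its time derivative are $O(T^2\lambda^4\eta)$ in $H^4$.
They are supported in $r\le R+1+2T$. Hence
\begin{equation}\label{U}
\sum_{|\alpha|\le1}\|\partial^\alpha(U-e^{i\lambda t}\phi)\|_p\ls(\lambda T)^{-14},
\qquad1\le p\le\infty.
\end{equation}

To ensure compatibility, we also need a version of $\phi$ that vanishes near
$\partial\K$. Let $\phi_0$ be obtained by cutting off $\phi$ smoothly at distance
$\lambda^{-24}$ from the boundary. Since $\phi$ vanishes on $\partial\K$ and
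$|\nabla\phi|\ls\lambda^3$,
\begin{equation}\label{phi0}
\|\nabla(\phi-\phi_0)\|_2+\lambda\|\phi-\phi_0\|_2\ls\lambda^{-9},\qquad
\|\phi_0\|_{C^N}\ls\lambda^{24N+2}.
\end{equation}

\medskip\noindent{\bf Step 2: A complex family of solutions.}
Let $|\zeta|\le1$. In the two cases we put
\begin{align*}
&\text{(a)}\quad v_1=\zeta aU,\quad v_2=a\overline U,\quad w=v_1v_2,
&&Xy=a^2Q_0(|U|^2,y),\\
&\text{(b)}\quad v(t,x)=i\zeta a\,(\im U)(2t,x),
&&Xy=2ia\,(\im\partial_tU)(2t,x)\,\partial_ty.
\end{align*}
These functions solve all the equations except the one for $z$, which becomes
\begin{equation}\label{z}
\square z=Q_0(z,z)+\zeta Xz.
\end{equation}
Let $y_\zeta$ be the smooth solution of the linear Dirichlet problem
\begin{equation}\label{y}
\square y=\zeta Xy,\qquad(y,\partial_ty)|_{t=0}=(\phi_0,i\lambda\phi_0).
\end{equation}
Its Duhamel series shows that it is an entire function of $\zeta$ with values in
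the energy space.

For complex $b$ with $|b|\le a$, the function $z=-\log(1-by_\zeta)$ is a smooth
Dirichlet solution of \eqref{z} for a short time. So the Cauchy data of the whole
system are compatible. By \eqref{phi0} their norm is $O(a\lambda^{24N+3})$, which is
less than $\e$. By hypothesis, there is a smooth solution on $[0,T]$ with these
data. Its components other than $z$ are the ones above, by linear uniqueness.
Moreover $1-e^{-z}$ solves the equation in \eqref{y}, and so it equals $by_\zeta$ on
$[0,T]$. Thus $by_\zeta$ never takes the value $1$. As this holds for all $|b|\le a$,
\begin{equation}\label{omit}
|y_\zeta(t,x)|<1/a,\qquad0\le t\le T,\quad|\zeta|\le1.
\end{equation}

For real $\zeta$ we have a much better bound:
\begin{equation}\label{real}
\|y_\zeta'(t)\|_2\ls\lambda,\qquad0\le t\le T,\quad-1\le\zeta\le1.
\end{equation}
In case (b) the energy is conserved, because the coefficient of $\partial_ty$ is
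imaginary. In case (a), $w$ is real and
$$\frac d{dt}\int e^{-w}|y'|^2\,dx
=\int\partial_tw\,e^{-w}\bigl(|\partial_ty|^2-|\nabla y|^2\bigr)\,dx.$$
Since $|e^{i\lambda t}\phi|^2$ is independent of $t$, \eqref{U} gives $|w|\le1$ and
$|\partial_tw|\le1/T$. So \eqref{real} follows from Gronwall's inequality.

\medskip\noindent{\bf Step 3: The first variation.}
Let $\Psi=\overline U$ in case (a) and $\Psi=U$ in case (b). Let $0\le\theta(t)\le1$
equal one for $t\le T-1$ and vanish near $T$, with two derivatives bounded
uniformly. Define the entire function
$$F(\zeta)=\int_0^T\!\!\int y_\zeta\,\square(\theta\Psi)\,dx\,dt.$$
The function $\square(\theta\Psi)=\theta''\Psi+2\theta'\partial_t\Psi$ is supported in
$T-1\le t\le T$. By \eqref{U}, its $L^1_x$ and $L^{6/5}_x$ norms are $O(\lambda)$. So
\eqref{omit} gives $|F|\ls\lambda/a$ on the unit disc. On $[-1,1]$, \eqref{real} and
the inequality $\|y\|_6\ls\|\nabla y\|_2$ give $|F|\ls\lambda^2$. By Lemma \ref{bern},
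\begin{equation}\label{upper}
|F'(0)|\ls\lambda^2\ln(1/a).
\end{equation}

On the other hand, the Cauchy data of $y_\zeta$ do not depend on $\zeta$. Green's
formula therefore gives $F(\zeta)=F(0)+\zeta\iint\theta\Psi\,Xy_\zeta$, and so
$$F'(0)=\int_0^T\!\!\int\theta\,\Psi\,Xy_0\,dx\,dt.$$
By \eqref{phi0} and conservation of energy, $\|(y_0-U)'\|_2\ls\lambda^{-9}$. Also
$\|U\|_\infty\ls\lambda^2$ and $\|U'\|_2\ls\lambda$. We first replace $y_0$ by $U$, and
then use \eqref{U} to replace $U$ by $e^{i\lambda t}\phi$.

In case (a) this gives
$$
a^{-2}\int\Psi\,Xy_0\,dx=-\int\phi\,\nabla(\phi^2)\cdot\nabla\phi\,dx+O(\lambda^{-4})
=-\tfrac12\|\nabla(\phi^2)\|_2^2+O(\lambda^{-4}).
$$
Since $\phi$ is supported in a fixed ball,
$\|\nabla(\phi^2)\|_2\gtrsim\|\phi^2\|_6\gtrsim\|\phi^2\|_1\gtrsim1$. Hence
$|F'(0)|\gtrsim a^2T$.

In case (b) it gives
$$
a^{-1}\int\Psi\,Xy_0\,dx=-2\lambda^2e^{2i\lambda t}\cos(2\lambda t)\int\phi^3\,dx
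+O(\lambda^{-6}).
$$
Since $2\int\theta\,e^{2i\lambda t}\cos(2\lambda t)\,dt=T+O(1)$, we get
$|F'(0)|\gtrsim aT$. In both cases the result follows from \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Since $T_N(\e)$ is nondecreasing in $N$, we may assume that $N\ge4$. Fix $p\ge1$ with
$p\delta>50N+2$, and put $\e=\lambda^{-p}$ and $T=\e^{-2-\delta}$. Then
$(\lambda T)^{-20}$ is a fixed power of $\lambda$. So Lemma \ref{quasi} provides the
required quasimodes along a sequence $\lambda\to\infty$. If $T_N(\e)>T$, then
Proposition \ref{blow}(a) gives $\lambda^{p\delta-50N}\ls\lambda^2\ln\lambda$. This
is false for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(b)]
Let $\ell=\ln(1/\e)$ and $T=\e^{-1}\ell^{25N+4}$. In Lemma \ref{resonator}, take $l$ to
be the least even integer exceeding $C'\ell$, where $C'$ is a large fixed constant.
For small $\e$ we then have $\lambda\approx\ell$, $e^{-cl}\le(\lambda T)^{-20}$ and
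$|\int\phi^3|\ge\lambda^{-2}$. If $T_N(\e)>T$, then Proposition \ref{blow}(b) gives
$\ell^4\ls\ell^3$. This is false for small $\e$.
\end{proof}

Finally, we check that the exponent in Theorem \ref{main}(b) cannot be lowered. For
any solution of \eqref{S1}, the functions $v_1$, $v_2$ and $w-v_1v_2$ are linear
Dirichlet waves. The function $h=e^{-z-w/2}$ solves
$$\square h+\mathcal Vh=0,\qquad h|_{\partial\K}=1,\qquad
\mathcal V=Q_0(v_1,v_2)-\tfrac14Q_0(w,w),$$
and $z$ exists as long as the solution of this linear problem stays close to $1$. For
large $N$, conservation of energy shows that $\mathcal V$ and $\partial_t\mathcal V$ are
$O(\e^2)$ in $L^2\cap L^\infty$ for all time. Use the energy inequality for $h-1$ and
$\partial_th$, elliptic regularity, and $\|h-1\|_\infty\ls\|\nabla h\|_{H^1}$. These give
$|h-1|\ls\e+\e^2t$ for $t\le\e^{-2}$. Thus $T_N(\e)\ge c\,\e^{-2}$ for \eqref{S1},
outside of every obstacle.

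\begin{thebibliography}{99}

\bibitem{B} N. Burq, {\em D\'ecroissance de l'\'energie locale de l'\'equation des ondes
pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel},
Acta Math. {\bf180} (1998), 1--29.

\bibitem{CP} F. Cardoso and G. Popov, {\em Quasimodes with exponentially small errors
associated with elliptic periodic rays}, Asymptot. Anal. {\bf30} (2002), 217--247.

\bibitem{CSGS} S. N. Chandler-Wilde, E. A. Spence, A. Gibbs and V. P. Smyshlyaev,
{\em High-frequency bounds for the Helmholtz equation under parabolic trapping and
applications in numerical analysis}, SIAM J. Math. Anal. {\bf52} (2020); arXiv:1708.08415.

\bibitem{DHY} B. Ding, F. Hou and H. Yin, {\em The sharp lifespan of small data smooth
solutions to 2-D quadratic quasilinear wave equations in exterior domains},
arXiv:2606.13996.

\bibitem{DZ} S. Dyatlov and M. Zworski, {\em Mathematical theory of scattering
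resonances}, Amer. Math. Soc., 2019.

\bibitem{G} P. Godin, {\em The lifespan of solutions of exterior radial quasilinear
Cauchy--Neumann problems}, J. Hyperbolic Differ. Equ. {\bf5} (2008), 519--546.

\bibitem{HM} J. Helms and J. Metcalfe, {\em The lifespan for 3-dimensional quasilinear
wave equations in exterior domains}, Forum Math. {\bf26} (2014); arXiv:1204.4689.

\bibitem{H} L. H\"ormander, {\em Lectures on nonlinear hyperbolic differential
equations}, Springer, 1997.

\bibitem{J83} F. John, {\em Lower bounds for the life span of solutions of nonlinear
wave equations in three dimensions}, Comm. Pure Appl. Math. {\bf36} (1983), 1--35.

\bibitem{J87} F. John, {\em Existence for large times of strict solutions of nonlinear
wave equations in three space dimensions for small initial data}, Comm. Pure Appl.
Math. {\bf40} (1987), 79--109.

\bibitem{JK} F. John and S. Klainerman, {\em Almost global existence to nonlinear wave
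equations in three space dimensions}, Comm. Pure Appl. Math. {\bf37} (1984), 443--455.

\bibitem{KK} S. Katayama and H. Kubo, {\em Lower bound of the lifespan of solutions to
semilinear wave equations in an exterior domain}, J. Hyperbolic Differ. Equ. {\bf10}
(2013); arXiv:1009.1188.

\bibitem{KSS1} M. Keel, H. F. Smith and C. D. Sogge, {\em Global existence for a
quasilinear wave equation outside of star-shaped domains}, J. Funct. Anal. {\bf189}
(2002), 155--226.

\bibitem{KSS} M. Keel, H. F. Smith and C. D. Sogge, {\em Almost global existence for
quasilinear wave equations in three space dimensions}, J. Amer. Math. Soc. {\bf17}
(2004), 109--153.

\bibitem{Kl} S. Klainerman, {\em Global existence for nonlinear wave equations},
Comm. Pure Appl. Math. {\bf33} (1980), 43--101.

\bibitem{Ku} H. Kubo, {\em Uniform decay estimates for the wave equation in an exterior
domain}, Adv. Stud. Pure Math. {\bf47-1} (2007), 31--54.

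\bibitem{MS1} J. Metcalfe and C. D. Sogge, {\em Hyperbolic trapped rays and global
existence of quasilinear wave equations}, Invent. Math. {\bf159} (2005), 75--117.

\bibitem{MS2} J. Metcalfe and C. D. Sogge, {\em Long-time existence of quasilinear wave
equations exterior to star-shaped obstacles via energy methods}, SIAM J. Math. Anal.
{\bf38} (2006), 188--209.

\bibitem{St} P. Stefanov, {\em Resonances near the real axis imply existence of
quasimodes}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf330} (2000), 105--108.

\bibitem{V} G. Vodev, {\em Semi-classical resolvent estimates and regions free of
resonances}, Math. Nachr. {\bf287} (2014), 825--835.

\bibitem{Y} K. Yagdjian, {\em Parametric resonance and nonexistence of the global
solution to nonlinear wave equations}, J. Math. Anal. Appl. {\bf260} (2001), 251--268.

\end{thebibliography}

\end{document}
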